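\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{pro}[theorem]{Proposition}
\newtheorem*{thmA}{Theorem A}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\kk}{\mathbf k}
\newcommand{\dd}{\mathbf d}
\newcommand{\ee}{\mathbf e}
\newcommand{\ff}{\mathbf f}
\newcommand{\pp}{\mathsf p}
\newcommand{\A}{\mathcal A}
\newcommand{\F}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{\Large\bf Chaos and Lorenz attractors in the Kolmogorov flow\\ through the normal form of a three-mode interaction}
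\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Kolmogorov flow is the Navier--Stokes flow on a torus driven by a single steady Fourier mode. Its laminar state is linearly stable up to the Reynolds number $R=\sqrt2$. We prove that for every $R>\sqrt2$ the Kolmogorov flow on the standard three-dimensional torus has positive topological entropy for all sufficiently large forcing wave numbers. For $R$ slightly above $\sqrt2$ and an open set of flat three-dimensional tori it has a strange attractor, which is asymptotically stable in the whole phase space and consists of the translates of a Lorenz attractor. In two dimensions we obtain Lorenz attractors in the class of odd velocity fields, and positive entropy on the square torus, for intervals of Reynolds numbers accumulating at $\sqrt2$. The proof locates a point where three long waves forming a triad are neutral at once, computes the normal form there from the eigenfunctions of the original equation, and rescales it to the Shimizu--Morioka system. The only computer-assisted ingredient is a published theorem on that three-dimensional system.

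\noindent{\small{\bf Keywords:} Navier--Stokes equations; Kolmogorov flow; Mode interaction; Normal form; Lorenz attractor}
\end{abstract}

\section{Introduction}

When several modes of an evolution equation lose stability together, the nearby dynamics is governed by a normal form on a center manifold \cite{HI}. Jiang, An and Shi \cite{JAS} developed this method for the Turing--Hopf interaction in delayed reaction-diffusion systems. Their idea is to write the second and third order coefficients directly in terms of the eigenfunctions and multilinear forms of the original equation, with the products of Fourier modes deciding which terms survive. Known results on the unfolding then become theorems on a concrete partial differential equation.

A natural testing ground for this idea is the onset of turbulence, which Ruelle and Takens \cite{RT} attributed to strange attractors. In his seminar of 1958--59, Kolmogorov proposed to study the onset of turbulence in the simplest setting: a viscous fluid on a torus, driven by a steady sinusoidal force \cite{AM}. Meshalkin and Sinai \cite{MS} found the long-wave instability of the laminar flow, and Yudovich \cite{Yud} constructed secondary steady states. Marchioro \cite{Mar} showed that in two dimensions the laminar flow attracts everything if the gravest mode is forced. Time-periodic solutions were studied by Chen and Price \cite{CP1}, and formal long-wave equations were derived in \cite{Nep,Siv,DF}. Chaos has been observed numerically, both in truncations and in the full equations \cite{BF,PSF,CP2,CK}. To our knowledge it has not been proved for Kolmogorov's force.

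Rigorous chaos is known in several other fluid models. Vakulenko \cite{Vak1,Vak2} realized hyperbolic dynamics in convection problems by designing spatially inhomogeneous data. Torres de Lizaur \cite{TdL} did so for the Euler equations by designing a manifold of high dimension. Bedrossian and Punshon-Smith \cite{BPS} proved positivity of the Lyapunov exponent for stochastically forced Galerkin truncations. The closest result is in the recent preprint \cite{NSC}, which we know only from excerpts. For a particular viscosity, and a family of forces depending on a large integer and a small parameter, it gives a transverse homoclinic orbit of the Navier--Stokes equations on tori in an invariant symmetry class, and hence positive entropy.

The aim of this paper is to prove that the Kolmogorov flow itself is chaotic. The results are Theorems \ref{thm:3d} and \ref{thm:2d}, and they have three main features. First, the force is one prescribed Fourier mode, and only the periods of the flow and the Reynolds number $R$ are at our disposal. Secondly, in three dimensions $R$ need not be tuned: chaos occurs on the standard torus at \emph{every} $R$ above the linear threshold $\sqrt2$, for \emph{every} sufficiently large forcing wave number. Thirdly, the chaos can be attracting. For $R$ close to $\sqrt2$ and an open set of flat three-dimensional tori, an open set of initial data converges to a compact invariant set on which every orbit has a positive Lyapunov exponent. No symmetry is imposed on these data.

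We follow the strategy of \cite{JAS}, with a resonant triad of steady modes in place of the Turing--Hopf pair. For long waves the signs of the relevant coefficients can be found by hand. The triad normal form then contains the Shimizu--Morioka system as a scaling limit. The role of that system as a normal form goes back to Shilnikov, Shilnikov and Turaev \cite{SST} and Rucklidge \cite{Ruc}, and its Lorenz attractor was established by Capi\'nski, Turaev and Zgliczy\'nski \cite{CTZ}.

Section 2 contains the spectral decomposition and the reduction to a center manifold. Section 3 states the bifurcation theorem, whose proof is deferred to Section 6. Its hypotheses are verified for long waves in Section 4, and the consequences for Kolmogorov's problem are drawn in Section 5. Section 7 lists what remains open.

\section{Reduction based on Bloch decomposition}

Let $d\in\{2,3\}$. After normalizing the viscosity and the forcing wavelength, the equations are
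\begin{equation}\label{NS}
u_t+u\cdot\nabla u+\nabla p=\Delta u+R\sin x_2\,e_1,\qquad \nabla\cdot u=0,\qquad x\in\R^d .
\end{equation}
The laminar flow is $U=R\sin x_2\,e_1$, and we put $\theta=R^2/2$. For a lattice $\Lambda\subset\R^d$ containing $e_2$, let $H_\Lambda$ be the space of real, solenoidal, mean-zero $H^2$ fields with Fourier spectrum in $\Lambda$. These are fields on a flat torus, and \eqref{NS} defines a smooth local semiflow $S_t$ on $H_\Lambda$. It commutes with the translations that preserve $U$ and with the reflection $u(x)\mapsto-u(-x)$. Fields fixed by the reflection are called \emph{odd}.

With $\PP$ the Leray projection, $w=u-U$ satisfies
\begin{equation}\label{pert}
w_t=Lw+\tfrac12N(w,w),\qquad N(w,w')=-\PP\nabla\cdot(w\otimes w'+w'\otimes w),\qquad L=\Delta+N(U,\cdot).
\end{equation}
Write wave vectors as $k=(\alpha,\beta,\gamma)$, with $\gamma=0$ if $d=2$. The \emph{chain} $E_k$ is the space of complex solenoidal mean-zero fields with spectrum in $k+\Z e_2$. Each chain is invariant under $L$, and $L$ has a real matrix in the Fourier basis. We call $k$ \emph{stable} if the spectrum of $L$ on $E_k$ lies in $\Re\lambda<0$.

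Under the linearized flow the component $w_2$ obeys the closed Orr--Sommerfeld equation
\[
\partial_t\Delta w_2=\Delta^2w_2-R\sin x_2\,\partial_1(\Delta w_2+w_2).
\]
On the invariant subspace $\{w_2=0\}$ we have
\begin{equation}\label{squire}
\Re\langle Lw,w\rangle=-\|\nabla w\|_{L^2}^2 .
\end{equation}
So the eigenvalues with $\Re\lambda\ge0$, and their multiplicities, are those of the Orr--Sommerfeld equation. For $k\notin\Z e_2$ let $\omega_m$ be the coefficient of $\Delta w_2$ at $k+me_2$. The eigenvalue problem is
\begin{equation}\label{OS}
(\lambda+s_m)\omega_m=b(\rho_{m+1}\omega_{m+1}-\rho_{m-1}\omega_{m-1}),\qquad
s_m=|k+me_2|^2,\quad \rho_m=1-\frac1{s_m},\quad b=\frac{R\alpha}2 .
\end{equation}
In particular, every $k$ with $\alpha=0$ is stable.

As in \cite{MS}, we eliminate the harmonics $m\neq0$ by continued fractions. Let $|\beta|\le\frac12$ and $\Re\lambda>-1$, and put $s=s_0=|k|^2$ and $t_\pm=s_{\pm1}-1=s\pm2\beta$. The two tails of \eqref{OS} are diagonally dominant, so Gaussian elimination gives pivots satisfying
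\[
D_{\pm m}=\lambda+s_{\pm m}+b^2\rho_{\pm m}\rho_{\pm(m+1)}/D_{\pm(m+1)},\qquad m\ge1 .
\]
For $|m|\ge2$ we have $\rho_m>0$, and downward induction gives $\Re D_m\ge\Re\lambda+s_m$. Whenever $D_{\pm1}\ne0$, the number $\lambda$ is an eigenvalue of \eqref{OS} if and only if it is a zero of
\begin{equation}\label{F}
F(\lambda,k)=\lambda+s-\frac{\theta\alpha^2(1-s)}{2s}\,(\Xi_++\Xi_-),\qquad \Xi_\pm=\frac{\rho_{\pm1}}{D_{\pm1}} .
\end{equation}
A prime on $F$ denotes the derivative in $\lambda$.

The threshold $\sqrt2$ is classical. We need it for all Bloch parameters, so we include a proof.

\begin{lemma}\label{lem:stable}
If $\theta\le1$, every $k$ is stable. For each $\kappa_0>0$ there is $\theta_0>1$ such that, for $\theta\le\theta_0$, every $k$ with $|\beta|\le\frac12$ and $|k|\ge\kappa_0$ is stable.
\end{lemma}

\begin{proof}
We may assume $0\le\beta\le\frac12$ and $\Re\lambda\ge0$. If $s\ge1$, all $\rho_m$ are nonnegative and $\Re F\ge s$ for every $\theta$.

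Let $s<1$ and $\theta\le1$. By \eqref{F}, the inequality $\Re(\Xi_++\Xi_-)\le2s$ implies $\Re F\ge s^2>0$. Write $D_{\pm1}=\lambda+s_{\pm1}+\xi_\pm$. Since $\rho_m/s_m\le\frac14$, we have $|\xi_\pm|\le\alpha^2|\rho_{\pm1}|/8$. Also $\Re\xi_+\ge0$, so $\Re\Xi_+\le\min(t_+,\frac14)$. If $t_-\ge0$, then likewise $\Re\Xi_-\le t_-$, and we are done because $t_++t_-=2s$.

Let $t_-<0$. From $s_{-1}\ge\max(\alpha^2,\frac14)$ we get $|\xi_-|\le|t_-|/8\le\frac3{32}$. Hence $\Re D_{-1}>0$ and $\Re\Xi_-<0$. If $\beta\ge\frac15$, then $s^2\ge4\alpha^2\beta^2$ gives $\Re F\ge s-\alpha^2/(8s)>0$.

Finally let $\beta<\frac15$. Then $s_{-1}>\frac{16}{25}$, $|t_-|<\frac9{25}$, $\Re D_{-1}>\frac12$ and $|t_-|\le t_+<\frac45$. Put $\Xi_\pm^0=\rho_{\pm1}/(\lambda+s_{\pm1})$. Then
\[
|\Xi_+-\Xi_+^0|\le\frac{\alpha^2t_+^2}8\le\frac{st_+}8,\qquad
|\Xi_--\Xi_-^0|\le\frac{\alpha^2t_-^2}{4s_{-1}^3}\le\frac{st_+}2 .
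\]
The function $\varphi(a)=\Re\frac1{a(\lambda+a)}=(1+\frac{\Re\lambda}a)|\lambda+a|^{-2}$ decreases in $a>0$. Therefore
\[
\Re(\Xi_+^0+\Xi_-^0)=t_+\varphi(s_1)-|t_-|\varphi(s_{-1})\le2s\,\varphi(s_1)\le\frac{2s}{1+t_+}\le2s-st_+ .
\]
Adding the three bounds gives $\Re(\Xi_++\Xi_-)\le2s$, which proves the first assertion.

For $\kappa_0\le|k|\le1$ and bounded $\theta$, the eigenvalues of \eqref{OS} with $\Re\lambda\ge0$ are uniformly bounded. The second assertion follows from the first by compactness.
\end{proof}

\begin{lemma}\label{lem:long}
For $\theta$ in a bounded set there is $\kappa_0>0$ with the following property. If $0<|k|\le\kappa_0$, then \eqref{OS} has exactly one eigenvalue $\sigma(k)$ in $\Re\lambda\ge-\frac12$. It is real and simple, $F'=1+O(|k|)$ in this half-plane, and $\sigma$ is a positive smooth multiple of $G(k):=-sF(0,k)$. The function $G$ is even in $k$, is analytic in $(k,\theta)$ also at $k=0$, and
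\begin{equation}\label{G}
G=G_4+\theta\alpha^2\bigl(-3s^2+O(s^3+\beta^2s)\bigr),\qquad G_4=\theta\alpha^2(s-8\beta^2)-s^2 .
\end{equation}
\end{lemma}

\begin{proof}
For $\Re\lambda\ge-\frac34$ and small $k$, the functions $\Xi_\pm$ are analytic in all variables and are $O(|k|)$. By Cauchy's estimate, $\lambda\mapsto\lambda-F$ is a contraction of $\{\Re\lambda\ge-\frac12\}$ into a disc of radius $O(|k|)$, with constant $O(|k|)$. Its fixed point $\sigma$ is real by symmetry, and $\sigma\int_0^1F'(t\sigma,k)\,dt=-F(0,k)$.

At $\lambda=0$ we have $\Xi_\pm=t_\pm(1+t_\pm)^{-2}+O(\alpha^2t_\pm^2)$. Expanding in $t_\pm=s\pm2\beta$,
\[
\Xi_++\Xi_-=2s-16\beta^2-4s^2+O(s^3+\beta^2s).
\]
Since $G=\frac12\theta\alpha^2(1-s)(\Xi_++\Xi_-)-s^2$, this gives \eqref{G}.
\end{proof}

The quartic $G_4$ corresponds to the eddy viscosity of \cite{DF}. We write $G_6$ for the part of $G$ of degree six.

We now describe the singularity to be unfolded.
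\begin{enumerate}
\item[{\bf(H1)}] There are vectors $\kk_1,\kk_2$ and $\kk_3=\kk_1+\kk_2$ such that either $d=3$ and $\kk_1,\kk_2,e_2$ is a basis of $\Lambda$, or $d=2$ and $\kk_1,\kk_2$ is a basis of $\Lambda$ with $n(2\kk_1-\kk_2)=e_2$ for an integer $n\ge4$. The only spectrum of $L$ on the imaginary axis is a simple eigenvalue $0$ on each of the six chains $E_{\pm\kk_j}$.
\end{enumerate}
For $d=3$ the parameter is $\pp=(\kk_1,\kk_2)\in\R^6$, and $R$ is fixed. For $d=2$ it is $\pp=(\kk_1,R)\in\R^3$, and $n$ is fixed. Let {\bf(H1)} hold at $\pp_0$, and let $\mu_j(\pp)$ be the real eigenvalue on $E_{\kk_j}$ that vanishes at $\pp_0$.
\begin{enumerate}
\item[{\bf(H2)}] The derivative of $\mu=(\mu_1,\mu_2,\mu_3)$ at $\pp_0$ has rank three.
\end{enumerate}
For statements about attraction we shall also assume
\begin{enumerate}
\item[{\bf(H3)}] At $\pp_0$ the operator $L$ has no spectrum in $\Re\lambda>0$.
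\end{enumerate}

For $k=\pm\kk_j$, choose a null vector $\phi_k\in E_k$ with purely imaginary Fourier coefficients and $\phi_{-k}=\bar\phi_k$. Let $\psi_k$ be the spectral functional with $\psi_kL=0$ and $\psi_k\phi_k=1$.

A linear change of variables carries \eqref{pert} to a fixed torus, where it is a parabolic equation depending smoothly on $\pp$. We apply the center manifold theorem with parameters and symmetries (\cite[Chapter 2]{HI}; see also \cite{Mie}). It gives a $C^8$ family of locally invariant manifolds, which are graphs over $\{\sum_jz_j\phi_{\kk_j}+\mathrm{c.c.}:z\in\C^3\}$, and a reduced equation
\begin{equation}\label{red}
\dot z=V(z,\pp)
\end{equation}
that inherits the symmetries. Under {\bf(H3)} the reduction principle holds: a compact invariant set near $U$ that is asymptotically stable for \eqref{red} is asymptotically stable in $H_\Lambda$. The same is true within the odd fields.

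\section{The normal form and its Lorenz attractor}

The reflection acts on \eqref{red} by complex conjugation, so the odd fields correspond to $z\in\R^3$. Translations act through the torus
\begin{equation}\label{T2}
(z_1,z_2,z_3)\mapsto(e^{i\vartheta_1}z_1,e^{i\vartheta_2}z_2,e^{i(\vartheta_1+\vartheta_2)}z_3).
\end{equation}
If $d=3$, the translations in $x_1$ and $x_3$ give the whole torus, so $V$ commutes with \eqref{T2}.

If $d=2$, only a subgroup acts. A monomial can occur in $V_j$ only if its wave vector differs from $\kk_j$ by some $n_1\kk_1+n_2\kk_2\in\Z e_2$. This forces $n_1\in2n\Z$ and $n_1+2n_2=0$. For degree at most five we have $|n_1|\le6<2n$, so $n_1=n_2=0$.

Thus in both cases the Taylor polynomial of $V$ of degree five commutes with \eqref{T2} and has real coefficients. It begins with
\begin{equation}\label{NF}
\begin{aligned}
\dot z_1&=\mu_1z_1+c_1\bar z_2z_3+\ell|z_1|^2z_1+\cdots,\\
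\dot z_2&=\mu_2z_2+c_2\bar z_1z_3+\cdots,\\
\dot z_3&=\mu_3z_3+c_3z_1z_2+\cdots,
\end{aligned}
\end{equation}
where the dots stand for the other terms of degree at least three. Comparing coefficients in the invariance equation at $\pp_0$ gives
\begin{equation}\label{coef}
c_1=\psi_{\kk_1}N(\phi_{\kk_3},\phi_{-\kk_2}),\qquad
c_2=\psi_{\kk_2}N(\phi_{\kk_3},\phi_{-\kk_1}),\qquad
c_3=\psi_{\kk_3}N(\phi_{\kk_1},\phi_{\kk_2}),
\end{equation}
and, with $k=\kk_1$,
\begin{equation}\label{ell}
\ell=\psi_k\bigl(N(\phi_k,h_0)+N(\phi_{-k},h_2)\bigr),\qquad Lh_0=-N(\phi_k,\phi_{-k}),\qquad Lh_2=-\tfrac12N(\phi_k,\phi_k).
\end{equation}
Here $h_0\in E_0$ and $h_2\in E_{2k}$.

\begin{definition}
We call $\pp_0$ a \emph{triad point of Lorenz type} if {\bf(H1)} and {\bf(H2)} hold and
\begin{equation}\label{signs}
c_1\ne0,\qquad c_2c_3<0,\qquad \ell<0 .
\end{equation}
\end{definition}

By a \emph{Lorenz attractor} of a three-dimensional flow we mean the maximal invariant set $\A$ in the trapping region of the geometric model of Afraimovich, Bykov and Shilnikov \cite{ABS}. We use the following standard properties \cite{ABS,AP}.
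\begin{itemize}
\item $\A$ is compact and asymptotically stable.
\item $\A$ is singular hyperbolic. In particular, the linearized flow expands area uniformly on an invariant plane bundle over $\A$.
\item $\A$ has positive topological entropy and contains infinitely many periodic orbits.
\item Every $C^2$-close vector field has a Lorenz attractor in the same trapping region.
\end{itemize}

\begin{thmA}[Capi\'nski, Turaev and Zgliczy\'nski \cite{CTZ}]
For a nonempty open set of parameters $a_1,a_2>0$, the Shimizu--Morioka system
\begin{equation}\label{SM}
\dot X=Y,\qquad \dot Y=X-a_1Y-XZ,\qquad \dot Z=-a_2Z+X^2
\end{equation}
has a Lorenz attractor.
\end{thmA}

The following theorem is proved in Section 6.

\begin{theorem}\label{thm:bif}
Let $\pp_0$ be a triad point of Lorenz type. There is an open set of parameters, with $\pp_0$ in its closure, on which the following hold.
\begin{enumerate}
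\item[(i)] Equation \eqref{NS} has a three-dimensional locally invariant manifold of odd fields in $H_\Lambda$, on which the flow has a Lorenz attractor $\A$.
\item[(ii)] If {\bf(H3)} holds, $\A$ is asymptotically stable in the space of odd fields.
\item[(iii)] If {\bf(H3)} holds and $d=3$, the union $\widehat\A$ of the translates of $\A$ in $x_1$ and $x_3$ is asymptotically stable in $H_\Lambda$.
\end{enumerate}
\end{theorem}

The solutions in $\A$ are bounded for all $t\in\R$, hence smooth. Area expansion gives constants $c,\chi_0>0$ with
\begin{equation}\label{lyap}
\|DS_t(u)\|\ge c\,e^{\chi_0t}\qquad\text{for all }t\ge0\text{ and all }u\in\A .
\end{equation}
By symmetry the same bound holds on $\widehat\A$.

\section{Explicit formulas for long waves}

\subsection{Location of the triad}

Let $\eps>0$ be small and let $\eta,\zeta_1,\zeta_2$ be bounded real parameters. In each of three cases we define a wave vector $k(j,\zeta)$, linear in $(j,\zeta)$ and with first component $\eps j$, such that for some constant $h>0$
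\begin{equation}\label{Q}
G(k(j,\zeta))=h\,\eps^6j^2\bigl(Q(j,\zeta)+O(\eps)\bigr),\qquad Q(j,\zeta)=\eta j^2-3j^4-\zeta^2\qquad(j\ne0).
\end{equation}
The bracket is analytic in $(\eps,\eta,\zeta)$, also at $\eps=0$. We then take
\[
\kk_1=k(1,\zeta_1),\qquad \kk_2=k(2,\zeta_2).
\]

For $d=3$ we use a plane that is almost tangent to the cone $G_4=0$. We need vectors $\dd=(1,\beta_0,\gamma_0)$ and $\ee\perp e_1$ with
\begin{equation}\label{adm}
\beta_0\ne0,\qquad G_4(\dd)=\partial_\ee G_4(\dd)=0,\qquad \partial_\ee^2G_4(\dd)<0,\qquad G_6(\dd)<0 .
\end{equation}
Since $\partial_\beta G_4=-2\beta(7\theta\alpha^2+2s)$ is nonzero at $\dd$, the vectors $\dd,\ee,e_2$ are independent. Put $h=-G_6(\dd)/3$. Rescale $\ee$ so that $\partial_\ee^2G_4(\dd)=-2h$, and let $\ff$ be the multiple of $e_2$ with $\partial_\ff G_4(\dd)=h$. Then \eqref{Q} follows from Taylor's formula for
\begin{equation}\label{k3}
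k(j,\zeta)=\eps j(\dd+\eps^2\eta\,\ff)+\eps^2\zeta\,\ee .
\end{equation}

\medskip\noindent{\bf Case (1) $d=3$ and $\theta>1$ is arbitrary.}
The point $(1,0,\sqrt{\theta-1})$ lies on the cone. There $\partial_\gamma G_4\ne0$, $\partial_\beta G_4=0$, $\partial_\beta^2G_4=-18\theta$ and $G_6=-3\theta^3$. So \eqref{adm} holds at any sufficiently near point $\dd$ of the curve $G_4(1,\beta,\gamma)=0$ with $\beta_0\ne0$, if $\ee$ is tangent to this curve.

\medskip\noindent{\bf Case (2) $d=3$ and $\theta>1$ is close to $1$.}
Take $\gamma_0=0$ and $\ee$ parallel to $e_3$. Let $\beta_0$ be the positive root of $\theta(1-7\beta_0^2)=(1+\beta_0^2)^2$. It tends to $0$ as $\theta\to1$, and
\begin{equation}\label{plane}
G_4(\alpha\dd+\gamma e_3)=-\gamma^2\bigl((2+2\beta_0^2-\theta)\alpha^2+\gamma^2\bigr).
\end{equation}
Together with \eqref{G}, this gives \eqref{adm}.

\medskip\noindent{\bf Case (3) $d=2$.}
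Take $\theta=1+\eta\eps^2$ and $k(j,\zeta)=(\eps j,\eps^2\zeta/3)$. Here
\begin{equation}\label{G42}
G_4=(\theta-1)\alpha^2s-\beta^2s-8\theta\alpha^2\beta^2,
\end{equation}
and \eqref{Q} holds with $h=1$.

\begin{pro}\label{pro:lin}
There are parameters $(\eta,\zeta_1,\zeta_2)=(28,5,-8)+O(\eps)$ for which the following hold.
\begin{enumerate}
\item[(1)] In Case (1), {\bf(H1)} and {\bf(H2)} hold for all small $\eps$ outside a countable set.
\item[(2)] In Case (2), {\bf(H1)}--{\bf(H3)} hold for all small $\eps$.
\item[(3)] In Case (3), {\bf(H1)}--{\bf(H3)} hold for every large $n$, with $\eps=\eps_n\sim(6n)^{-1/2}$.
\end{enumerate}
\end{pro}

\begin{proof}
The equations $Q(1,\zeta_1)=Q(2,\zeta_2)=Q(3,\zeta_1+\zeta_2)=0$ have the solution $(\eta,\zeta_1,\zeta_2)=(28,5,-8)$. The Jacobian there is
\[
\det\begin{pmatrix}1&-10&0\\4&0&16\\9&6&6\end{pmatrix}=-1296 .
\]
By \eqref{Q} and the implicit function theorem, there is an analytic curve $(\eta,\zeta_1,\zeta_2)(\eps)$, $0\le\eps<\eps_0$, on which $\sigma(\kk_j)=0$ for $j=1,2,3$. For $\eps>0$ the derivative of $\mu$ in $(\eta,\zeta_1,\zeta_2)$ is invertible along the curve. This gives {\bf(H2)} for $d=3$.

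For $d=2$ we must also satisfy $\eps^2(2\zeta_1-\zeta_2)=3/n$. Along the curve the left side is $18\eps^2+O(\eps^3)$ and has positive derivative. So for every large $n$ the curve meets this hypersurface, transversally, at some $\eps_n$. The hypersurface is parametrized by $\pp=(\kk_1,R)$, and {\bf(H2)} follows.

Next consider a fixed $(n_1,n_2)\in\Z^2$, and write $n_1\kk_1+n_2\kk_2=k(j,\zeta)$. Then $j=n_1+2n_2$, and $\zeta\to5j-18n_2$ as $\eps\to0$. If $j=0$, this vector is stable. For $\eta=28$ we have
\[
Q(1,\zeta)=25-\zeta^2,\qquad Q(2,\zeta)=64-\zeta^2,\qquad Q(3,\zeta)=9-\zeta^2,\qquad Q(j,\zeta)<0\ \ (j\ge4).
\]
For $j=1,2,3$ the limit of $\zeta$ is congruent to $5,-8,-3$ modulo $18$, respectively. Hence
\begin{equation}\label{each}
\text{each fixed combination $n_1\kk_1+n_2\kk_2$ other than $\pm\kk_1,\pm\kk_2,\pm\kk_3$ is stable for small $\eps$.}
\end{equation}

\emph{Case (1).} Fix such a combination with $j\ne0$. Equation \eqref{OS} defines a real analytic family of real operators $T(\eps)$, $0<\eps<\eps_0$, with compact resolvent. Their spectra lie in a half-strip $\{\Re\lambda\le C,\ |\Im\lambda|\le C\}$, locally uniformly in $\eps$.

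Let $B$ be the set of $\eps$ for which $T(\eps)$ has eigenvalues $\lambda,\lambda'$, possibly equal, with $\lambda+\lambda'=0$. It contains every $\eps$ for which there is spectrum on the imaginary axis. Locally, $B$ is the zero set of the analytic function $\prod_{i\le i'}(\lambda_i+\lambda_{i'})$, where the $\lambda_i$ are the eigenvalues inside a fixed large contour. So the set of accumulation points of $B$ in $(0,\eps_0)$ is open and closed. By \eqref{each} it omits all small $\eps$, and it is therefore empty.

Thus $B$ is countable. Removing these sets for all $(n_1,n_2)$ gives {\bf(H1)}.

\emph{Cases (2) and (3).} Fix a small $\kappa_0$ in Lemma \ref{lem:long}, and take $\theta\le\theta_0$ as in Lemma \ref{lem:stable}. It remains to consider chains with a representative $0<|k|\le\kappa_0$.

In Case (2) such a representative lies in the plane spanned by $\kk_1$ and $\kk_2$, because on that plane $\beta=(\beta_0+O(\eps^2))\alpha$. As $\beta_0$ is small, \eqref{G} and \eqref{plane} give
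\[
G/s\le C\eps^2\alpha^2-2\alpha^4-\gamma^2/4 .
\]
In Case (3), \eqref{G} and \eqref{G42} give
\[
G/s\le C\eps^2\alpha^2-2\alpha^4-\beta^2/2 .
\]
In both cases $G\ge0$ forces $(j,\zeta)$ into a bounded set independent of $\eps$. This leaves finitely many pairs $(n_1,n_2)$, and \eqref{each} applies to them.
\end{proof}

\subsection{The coefficients}

We first eliminate the short waves from the steady equation. Let $\Pi$ be the projection onto Fourier modes with $|\beta|<\frac12$, and let $W$ be a trigonometric polynomial whose wave vectors are $O(\eps)$. We solve
\begin{equation}\label{fast}
(I-\Pi)\bigl(Lw+\tfrac12N(w,w)\bigr)=0,\qquad w=W+\tilde w,\qquad \Pi\tilde w=0,
\end{equation}
for $\tilde w$ as a power series in $W$, up to degree three.

This is possible for the following reason. At zero wave vector the linear operator acting on $\tilde w$ is $\tilde w\mapsto\partial_2^2\tilde w-(I-\Pi)\partial_2(\tilde w_2U)$, which is triangular and invertible. It depends analytically on the wave vector, and hence so do the coefficients of the series. For this purpose $W$ need not be solenoidal or of mean zero. Up to degree three we then have
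\begin{equation}\label{slow}
Lw+\tfrac12N(w,w)=\F(W):=\Delta W-\PP\nabla\cdot(W\otimes W+\Sigma),\qquad \Sigma=\Pi\bigl((U+\tilde w)\otimes(U+\tilde w)\bigr).
\end{equation}
Write $\F(W)=\F_1W+\frac12\F_2(W,W)+\frac16\F_3(W,W,W)$. We identify a single Fourier mode with its amplitude, and write $\PP_k$ for the orthogonal projection onto $k^\perp$.

\begin{lemma}\label{lem:slow}
Let $W$ and $W'$ be solenoidal modes with wave vectors $k$ and $k'$, and put $k''=k+k'$. Suppose that these three vectors and their first components $\alpha,\alpha',\alpha''$ all have size comparable to $\eps$. Then
\begin{gather}
(\F_1W)_2=-F(0,k)W_2,\qquad |W|\le C|W_2|+C\eps^{-2}|\F_1W|,\label{F1}\\
\F_2(W,W')=-i\,\PP_{k''}\bigl[(k'\cdot W)W'+(k\cdot W')W-2\theta\alpha''W_2W_2'\,e_1\bigr]+O(\eps^3|W||W'|).\label{F2}
\end{gather}
Moreover, $\F_3$ has norm $O(\eps)$ on modes with wave vectors $O(\eps)$.
\end{lemma}

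\begin{proof}
Let $\Sigma_i$ be the symbol of the part of $\Sigma$ of degree $i$. It is analytic in the wave vectors. By the reflection symmetry, $\Sigma_1$ is odd and $\Sigma_2$ is even in them. Hence $\F_1=O(\eps^2)$ and $\F_3=O(\eps)$, and $\Sigma_2$ differs by $O(\eps^2)$ from its value at zero wave vectors.

To find that value, take $W$ constant. Then $U+\tilde w=v(x_2)e_1$ with $v''-W_2v'+R\sin x_2=0$. So $v=\Im\bigl(Re^{ix_2}/(1+iW_2)\bigr)$, and
\[
\Sigma=\frac{\theta}{1+W_2^2}\,e_1\otimes e_1=\theta(1-W_2^2+\cdots)\,e_1\otimes e_1 .
\]
This proves \eqref{F2}.

The identity in \eqref{F1} is the elimination that led to \eqref{F}. If $W_2=0$, the linear part of $\tilde w$ also has zero second component, so \eqref{squire} gives $|\F_1W|\ge|k|^2|W|$. A general $W$ is the sum of such a vector and a multiple of $\PP_ke_2$ of size at most $C|W_2|$. Since $\F_1=O(\eps^2)$, the inequality in \eqref{F1} follows.
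\end{proof}

\begin{pro}\label{pro:coef}
At the points of Proposition \ref{pro:lin}, the inequalities \eqref{signs} hold for small $\eps$. With $\phi_k$ normalized by $(\Pi\phi_k)_2=i\alpha$, we have
\begin{align*}
(c_1,c_2,c_3)&=\frac{2\theta\beta_0}{|\dd|^2}\,\eps^2\,(-6,-3,2)+O(\eps^3)&&\text{in Cases (1) and (2)},\\
(c_1,c_2,c_3)&=\frac{\eps^3}3\,(-150,60,-10)+O(\eps^4)&&\text{in Case (3)}.
\end{align*}
\end{pro}

\begin{proof}
For $k=\pm\kk_j$ let $W_k=\Pi\phi_k$. Then $\F_1W_k=0$, so $|W_k|\le C\eps$ by \eqref{F1}. If $(\lambda-L)w=g$ for a solenoidal mode $g$ with wave vector $k$, the elimination of Section 2 gives $(\Pi w)_2=g_2/F(\lambda,k)$. Taking the residue at $\lambda=0$,
\begin{equation}\label{psi}
\psi_k(g)=\frac{g_2}{i\alpha F'(0,k)} .
\end{equation}

\emph{Quadratic terms.} Let $k$, $k'$ and $k''=k+k'$ be critical, and take $W=tW_k+t'W_{k'}$ in \eqref{slow}. Then $w=t\phi_k+t'\phi_{k'}+\cdots$. Apply $\psi_{k''}$ to the coefficient of $tt'$. Since $\psi_{k''}L=0$, we obtain
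\[
\psi_{k''}N(\phi_k,\phi_{k'})=\frac{q(k,k')}{F'(0,k'')},\qquad q(k,k')=\frac{\F_2(W_k,W_{k'})_2}{i\alpha''},
\]
and $F'=1+O(\eps)$.

If $d=3$, the vectors $k$ and $k'$ are parallel up to $O(\eps^2)$. So $k'\cdot W_k$ and $k\cdot W_{k'}$ are $O(\eps^3)$, and \eqref{F2} gives
\[
q(k,k')=\frac{2\theta\alpha\alpha'\alpha''\beta''}{|k''|^2}+O(\eps^3)=\frac{2\theta\beta_0}{|\dd|^2}\,\alpha\alpha'+O(\eps^3).
\]
If $d=2$, then $W_k=i(-\beta,\alpha)$, and \eqref{F2} gives
\[
q(k,k')=\frac{(\alpha\beta'-\beta\alpha')(|k'|^2-|k|^2)+2\theta\alpha\alpha'\alpha''\beta''}{|k''|^2}+O(\eps^4).
\]
The labels $(j,\zeta)$ of $\kk_1,\kk_2,\kk_3$ are $(1,5)$, $(2,-8)$, $(3,-3)$, up to $O(\eps)$. Substituting in \eqref{coef} gives the stated values. For $d=2$ the three quotients are $(-90-60)/1$, $(144+96)/4$ and $(-54-36)/9$.

\emph{Cubic term.} Let $k=\kk_1$ and $\Gamma=2\theta\alpha\beta/|k|^2$. In all cases $|\Gamma|\ge c\eps$. Since $Q(2,10)=-36$, the number $F(0,2k)$ is positive and comparable to $\eps^4$. Let $H$ be the solenoidal mode with wave vector $2k$ that solves $\F_1H=-\frac12\F_2(W_k,W_k)$.

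Take $W=zW_k+z^2H+\mathrm{c.c.}$ in \eqref{slow}. Then $\F(W)$ has no terms of degree one or two. Hence the coefficients of $z^2$ and $|z|^2$ in $w$ are the fields $h_2$ and $h_0$ of \eqref{ell}. Applying $\psi_k$ to the coefficient of $z^2\bar z$ gives
\[
\ell=\psi_k\bigl(\F_2(W_{-k},H)+\tfrac12\F_3(W_k,W_k,W_{-k})\bigr).
\]
By Lemma \ref{lem:slow} and \eqref{psi}, the term with $\F_3$ is $O(\eps^3)$. For parallel wave vectors the first two terms in \eqref{F2} vanish. Therefore
\[
H_2=2i\alpha\,\frac{\Gamma\alpha^2+O(\eps^4)}{2F(0,2k)} .
\]
In particular $|H_2|\ge c$, and \eqref{F1} yields $|H|\le C|H_2|$. A second use of \eqref{F2} gives
\[
F'(0,k)\,\ell=-\frac{\Gamma^2\alpha^4}{F(0,2k)}\bigl(1+O(\eps)\bigr)+O(\eps^3).
\]
The first term is at most $-c\eps^2$. Thus $\ell<0$.
\end{proof}

\section{Application to Kolmogorov's problem}

Besides \eqref{NS}, we consider the usual form of the problem on the standard torus $\mathbb T^d=(\R/2\pi\Z)^d$, with viscosity $\nu>0$ and forcing wave number $K\in\mathbb N$:
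\begin{equation}\label{std}
u_t+u\cdot\nabla u+\nabla p=\nu\Delta u+\nu^2K^3R\sin(Kx_2)\,e_1,\qquad\nabla\cdot u=0,\qquad\int_{\mathbb T^d}u\,dx=0 .
\end{equation}
We call \eqref{std} \emph{chaotic} if it has a compact invariant set of smooth solutions on which the flow is conjugate, after a constant change of time scale, to a Lorenz attractor, and on which \eqref{lyap} holds. Such a set has positive topological entropy and contains infinitely many periodic orbits. By Lemma \ref{lem:stable}, the laminar solution of \eqref{std} is linearly stable for every $K$ when $R\le\sqrt2$.

\begin{theorem}\label{thm:3d}
Let $d=3$.
\begin{enumerate}
\item For every $R>\sqrt2$ there is $K_0$ such that \eqref{std} is chaotic for all integers $K\ge K_0$ and all $\nu>0$.
\item There is $R_*>\sqrt2$ with the following property. For every $R\in(\sqrt2,R_*)$ there is a nonempty open set of pairs $(\kk_1,\kk_2)$ such that, for $\Lambda=\Z\kk_1+\Z\kk_2+\Z e_2$, equation \eqref{NS} has a compact invariant set $\widehat\A$ that is asymptotically stable in $H_\Lambda$. This set is the union of the translates of a Lorenz attractor, and \eqref{lyap} holds at each of its points.
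\end{enumerate}
\end{theorem}

\begin{proof}
Part 2 follows from Case (2) of Propositions \ref{pro:lin} and \ref{pro:coef}, together with Theorem \ref{thm:bif}(iii).

For part 1, Case (1) and Theorem \ref{thm:bif}(i) give, at the prescribed $R$, a nonempty open set of $(\kk_1,\kk_2)\in\R^6$ for which $\A$ exists. For every large $K$ this set contains a point of $K^{-1}\Z^6$, and then $K\Lambda\subset\Z^3$. The map $u(x,t)\mapsto\nu K\,u(Kx,\nu K^2t)$ embeds the solutions of \eqref{NS} in $H_\Lambda$ among those of \eqref{std}. The image of $\A$ is the required set.
\end{proof}

\begin{theorem}\label{thm:2d}
Let $d=2$. For every sufficiently large integer $n$ there are a nonempty open interval $I_n$, on which $R^2=2+\frac{28}{3n}(1+o(1))$, and a nonempty open set $B_n\subset\R^2$, with the following properties.
\begin{enumerate}
\item For $R\in I_n$, $\kk_1\in B_n$ and $\Lambda=\Z\kk_1+\Z n^{-1}e_2$, equation \eqref{NS} has a Lorenz attractor that is asymptotically stable in the space of odd fields in $H_\Lambda$.
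\item For $R\in I_n$, all $\nu>0$ and all sufficiently large multiples $K$ of $n$, equation \eqref{std} is chaotic.
\end{enumerate}
\end{theorem}

\begin{proof}
Use Case (3), in which $R^2=2+2\eta\eps_n^2$. Let $B_n\times I_n$ be a box in the open set of Theorem \ref{thm:bif}, close to $\pp_0$. Part 1 is Theorem \ref{thm:bif}(ii). For a large multiple $K$ of $n$, choose $\kk_1\in B_n\cap K^{-1}\Z^2$. Then $K\Lambda\subset\Z^2$, and we rescale as before.
\end{proof}

\section{Proof of Theorem \ref{thm:bif}}

Fix $a_1,a_2$ as in Theorem A. By {\bf(H2)} we may first restrict $\pp$ to a three-dimensional slice on which $\mu$ is a coordinate. The symbols $c_j$ and $\ell$ denote the values at $\mu=0$. Write $V=V^5+V^{\rm rem}$, where $V^5$ is the Taylor polynomial of degree five in $z$. Then
\begin{equation}\label{rem}
|D_z^iV^{\rm rem}|\le C|z|^{6-i},\qquad i=0,1,2 .
\end{equation}

\medskip\noindent{\bf Step 1. Coordinates near the first mode.}

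Put $z_1=re^{i\vartheta}$, $z_2=y_1$ and $z_3=e^{i\vartheta}y_2$, and consider the region $|y|\le r\ll1$. The torus \eqref{T2} acts by shifting $\vartheta$ and by multiplying $y$ by unit complex numbers. Hence the equations given by $V^5$ do not contain $\vartheta$, are even in $y$ for $r$ and $\vartheta$, and are odd in $y$ for $y$. By \eqref{NF} they read
\begin{equation}\label{polar}
\begin{aligned}
\dot r&=f(r)+c_1\Re(\bar y_1y_2)+O\bigl((r+|\mu|)|y|^2\bigr),\\
\dot y&=M(r)y+O(|y|^3/r),\qquad\qquad \dot\vartheta=O(|y|^2/r).
\end{aligned}
\end{equation}
Here $f$ and $M$ are real polynomials in $r$:
\[
f(r)=\mu_1r+(\ell+O(\mu))r^3+O(r^5),\qquad
M(r)=\begin{pmatrix}\mu_2&(c_2+O(\mu))r\\(c_3+O(\mu))r&\mu_3\end{pmatrix}+O(r^2).
\]

\medskip\noindent{\bf Step 2. Choice of the parameters.}

By \eqref{signs} there is a real number $c_0$ with $c_0^2=-c_2c_3$ and $c_0c_1c_2<0$. For small $\delta>0$ put $\tau=-2\ell\delta^2/a_2>0$. We choose $\mu$ so that
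\begin{equation}\label{tune}
f(\delta)=0,\qquad \operatorname{tr}M(\delta)=-a_1\tau,\qquad \det M(\delta)=-\tau^2 .
\end{equation}
To see that this is possible, write $\mu=\delta\tilde\mu$ and divide the three equations by $\delta^2$, $\delta$ and $\delta^2$. At $\delta=0$ they become
\[
\tilde\mu_1=0,\qquad\tilde\mu_2+\tilde\mu_3=0,\qquad\tilde\mu_2\tilde\mu_3=c_2c_3 .
\]
The solution $(0,c_0,-c_0)$ has Jacobian $2c_0\ne0$. So \eqref{tune} has a solution $\mu(\delta)=\delta(0,c_0,-c_0)+O(\delta^2)$. With $M_0=M(\delta)$ we obtain
\begin{equation}\label{M0}
\begin{gathered}
M_0=\delta\begin{pmatrix}c_0&c_2\\c_3&-c_0\end{pmatrix}+O(\delta^2),\qquad
M'(\delta)=\begin{pmatrix}0&c_2\\c_3&0\end{pmatrix}+O(\delta),\\
M_0^2=-a_1\tau M_0+\tau^2I,\qquad f'(\delta)=-a_2\tau+O(\delta^3).
\end{gathered}
\end{equation}

\medskip\noindent{\bf Step 3. Rescaling.}

Define positive constants $\varrho$, of order $\delta^3$, and $\chi$, of order $\delta^{5/2}$, by
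\[
\varrho=\frac{\tau^2}{2c_0^2\delta},\qquad\chi^2=-\frac{c_2\,\tau\varrho}{c_0c_1}.
\]
Introduce $(X,Y,Z)\in\C^2\times\R$ by
\[
y_1=\chi X,\qquad (M_0y)_1=\chi\tau Y,\qquad r=\delta+\varrho Z .
\]
On bounded sets of these variables, \eqref{M0} gives
\[
y_2=\chi\Bigl(-\frac{c_0}{c_2}X+O(\delta)\Bigr),\qquad (M_0M'(\delta)y)_1=\chi\bigl(-2c_0^2\delta X+O(\delta^2)\bigr).
\]
Substituting in \eqref{polar}, we find
\begin{align*}
\chi\dot X&=\chi\tau Y+O(\chi\delta^3),\\
\chi\tau\dot Y&=\chi\tau^2(X-a_1Y)-2c_0^2\delta\varrho\chi\,XZ+O(\chi\delta^5),\\
\varrho\dot Z&=-a_2\tau\varrho Z-\frac{c_0c_1}{c_2}\chi^2|X|^2+O(\delta^6),\qquad\dot\vartheta=O(\delta^4).
\end{align*}
These errors are polynomials in the scaled variables, possibly divided by $r/\delta=1+O(\delta^2)Z$. So they satisfy the same bounds in $C^2$.

By \eqref{rem}, the remainder $V^{\rm rem}$ adds $O(\delta^6)$ to $\dot r$ and $\dot y$, and $O(\delta^5)$ to $\dot\vartheta$. These bounds also hold in $C^2$ in the scaled variables. In the time $\tau t$, the largest resulting error is in the equation for $Y$, where it is $O(\delta^7/(\chi\tau^2))=O(\delta^{1/2})$. Thus, in this time, the full equation \eqref{red} differs by $O(\delta^{1/2})$ in $C^2$, on bounded sets, from
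\begin{equation}\label{CSM}
X'=Y,\qquad Y'=X-a_1Y-XZ,\qquad Z'=-a_2Z+|X|^2,\qquad\vartheta'=0 .
\end{equation}

The set where $X$ and $Y$ are real and $\vartheta=0$ consists of odd fields and is invariant for \eqref{red}. On it, \eqref{CSM} is \eqref{SM}. By Theorem A and persistence, \eqref{red} has a Lorenz attractor $\A$ there for every small $\delta$. For fixed $\delta$, the $C^2$-closeness to \eqref{CSM} continues to hold for all $\pp$ near the chosen value, also off the slice. This proves (i), and (ii) follows from the reduction principle.

\medskip\noindent{\bf Step 4. Stability under perturbations that are not odd.}

Let $d=3$. Now $V$ commutes exactly with \eqref{T2}. So the equations for $(X,Y,Z)$ do not contain $\vartheta$, and they commute with conjugation and with the rotations $(X,Y)\mapsto e^{i\varphi}(X,Y)$. Let $\mathcal B$ be the union of the rotations of $\A$. By the reduction principle it suffices to show that $\mathcal B$ is asymptotically stable in $\C^2\times\R$.

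As for the complex Lorenz equations \cite{FGM}, we use $J=\Im(\bar XY)$. The cone $\mathcal C=\{J=0\}$ is the union of the rotations of the real subspace. It is therefore invariant, and $\mathcal B$ is asymptotically stable relative to $\mathcal C$.

Let $E=J'+a_1J$, with the derivative taken along \eqref{red} in the scaled time. For \eqref{CSM} this expression vanishes identically. So, on a fixed large ball, $\|E\|_{C^2}$ is as small as we wish. Also $E=0$ on $\mathcal C$.

For fixed $Z$ the cone spans $\C^2$ over $\R$. Hence $\nabla_{X,Y}E=0$ at $X=Y=0$, and
\[
|\nabla_{X,Y}E|\le C\|E\|_{C^2}|(X,Y)| .
\]
Since $J$ is a nondegenerate quadratic form, the distance from $(X,Y)\neq0$ to the cone is at most $C|J|/|(X,Y)|$. Integrating along the segment to the nearest point of the cone gives $|E|\le C\|E\|_{C^2}|J|\le\frac12a_1|J|$. Consequently $|J|$ decays at rate at least $a_1/2$ as long as the orbit stays in the ball.

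Let $\mathcal N$ be a small compact neighborhood of $\mathcal B$ in $\C^2\times\R$. By relative stability there is $T>0$ such that the time-$T$ map sends $\mathcal N\cap\mathcal C$ into the interior of $\mathcal N$. By compactness and the decay of $J$, for small $\kappa>0$ this map sends the neighborhood $\mathcal N\cap\{|J|\le\kappa\}$ into its own interior.

On the maximal invariant set of this neighborhood $J=0$, since otherwise $|J|$ would be unbounded in backward time. That set therefore lies in $\mathcal N\cap\mathcal C$, and so it equals $\mathcal B$. Hence $\mathcal B$ is asymptotically stable, which proves (iii). \hfill$\square$

\section{Conclusion}

We have shown that one steady Fourier mode of forcing is enough to make the Navier--Stokes equations chaotic. In three dimensions this happens on the standard torus at every Reynolds number above $\sqrt2$, once the forcing wave number is large. On suitable flat tori, and for $R$ close to $\sqrt2$, a strange attractor bifurcates directly from the laminar flow. Only three quadratic coefficients and one cubic coefficient of the normal form are needed, and the long-wave limit determines their signs.

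Several questions remain open. We give no numerical values for $K_0$ and $R_*$. On the standard tori we do not claim that the chaotic sets attract. In two dimensions attraction is proved only among odd fields, because the symmetry \eqref{T2} used in Step 4 is then only approximate. Finally, Kolmogorov also asked about the limit of vanishing viscosity with the torus and the force fixed. That limit lies outside the reach of a local bifurcation analysis and is not addressed here.

\end{document}
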